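\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{theor}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Dc}{\mathcal D}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[The Lenard--Balescu correction at the critical timescale]{The Lenard--Balescu correction at the critical timescale in dimension one}
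\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a tagged particle in a mean-field gas of $N$ particles at thermal equilibrium on the circle. The Lenard--Balescu correction to its dynamics has been justified on timescales $N^r$ with $r$ small. We determine the correction up to time $N^{1/3}(\log N)^{1/4}$, at any temperature. On the critical timescale $N^{1/3}$ the fluctuations of the gas become nonlinear: they converge to the solution of a Vlasov equation with white noise initial data, for which we prove global existence and uniqueness. The correction is a Fokker--Planck operator whose coefficient is the mean-square velocity displacement along the characteristics of this equation. It reduces to the Lenard--Balescu coefficient at small rescaled times.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{General overview}
Let $N+1$ classical particles move on the circle $\T=\R/\Z$, coupled by an even potential $V$ in the mean-field scaling,
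\begin{equation}\label{eq:Newton}
\dot x_j=v_j,\qquad \dot v_j=-\frac1N\sum_{l=0}^NV'(x_j-x_l),\qquad 0\le j\le N.
\end{equation}
Particle $0$ is tagged, and the others form a bath at inverse temperature $\beta$: the initial law has density proportional to
\begin{equation}\label{eq:init}
f^\circ(v_0)\,\exp\Big(-\frac\beta2\sum_{j=1}^Nv_j^2-\frac\beta{2N}\sum_{1\le j\ne l\le N}V(x_j-x_l)\Big).
\end{equation}
Write $f_N^t$ for the density of $v_0(t)$, $M(v):=(\frac\beta{2\pi})^{1/2}e^{-\beta v^2/2}$ for the Maxwellian, and $\K:=2\pi\Z\setminus\{0\}$. The theory of Lenard and Balescu~\cite{Bal,Len} predicts that $f_N^{Nt}$ follows the Fokker--Planck equation
\begin{equation}\label{eq:FP}
\partial_tf=\partial_v\big(D_\beta(\partial_vf+\beta vf)\big),\qquad D_\beta(v):=M(v)\sum_{k\in\K}\frac{\pi|k|\widehat V(k)^2}{|\e_k(v)|^2},
\end{equation}
where screening enters through the dispersion function
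\begin{equation}\label{eq:disp}
\e_k(v):=1-\widehat V(k)\Big(\pv\!\int_\R\frac{M'(v')}{v'-v}\,dv'+i\pi\sgn(k)M'(v)\Big).
\end{equation}
The nonlinear Lenard--Balescu operator vanishes in dimension one, but the tagged particle operator~\eqref{eq:FP} does not.

\medskip
No derivation of~\eqref{eq:FP} from~\eqref{eq:Newton} is known. Duerinckx and Saint-Raymond~\cite{DSR} proved its consistency at shorter times. In any dimension, for positive definite $V\in W^{4,\infty}$ and at high temperature, they showed that $N\partial_tf_N^t$ at time $t=N^r\tau$, $0<r<\frac1{18}$, converges weakly to the right-hand side of~\eqref{eq:FP} with $f=f^\circ$. Duerinckx and Le Bihan~\cite{DLB} record this as the best available result and note that it could be improved at best to $r<\frac14$. Away from equilibrium, Duerinckx~\cite{D} proved an analogous statement for $t\ll\log N$. The timescale $t\sim N$ has been reached in two simplified models without screening: a truncated hierarchy with added diffusion~\cite{DLB}, and a free gas in a large box of dimension at least four, treated by Bodineau and Le Bris~\cite{BLB}.

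\medskip
The time $N^{1/3}$ is a natural barrier for expansions around free transport. By time $t$ a velocity has changed by about $(t/N)^{1/2}$, hence a position by about $(t^3/N)^{1/2}$. For $t\sim N^{1/3}$ the particles have left their free trajectories by a distance comparable to the size of the torus. This is the resonance broadening time of Dupree~\cite{Dup}; see also~\cite[Section~1.3]{BLB}. The effect of mode coupling from that time on has long been debated in the related setting of quasilinear plasma theory~\cite{ALP,BEEB}.

\medskip
We describe the dynamics on the whole of this critical timescale, and a little past it. The limit turns out to be an infinite-volume nonlinear equation with random data.

\subsection{Main results}
Set $\eta:=N^{-1/3}$ and fix a velocity $w\in\R$. We observe the gas at time $t=\tau/\eta$, in a layer of velocities of width $\eta$ around $w$:
\begin{equation}\label{eq:rescale}
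\begin{gathered}
z_j(\tau):=\Big(x_j(t)-wt,\ \frac{v_j(t)-w}\eta\Big)\in\T\times\R,\\
\xi^N_\tau:=\eta\sum_{j=0}^N\delta_{z_j(\tau)}-m^N,\qquad m^N(u):=\eta^{-1}M(w+\eta u).
\end{gathered}
\end{equation}
In the variables $z=(x,u)$, the particles solve $\dot x=u$, $\dot u=E^N(\tau,x)$, where the field has Fourier coefficients $E^N_k=-ik\widehat V(k)\langle\xi^N_\tau,e^{-ikx}\rangle$. The limit equation is
\begin{equation}\label{eq:limit}
\left\{\begin{array}{l}
\partial_\tau\xi+u\,\partial_x\xi+E\,\partial_u\xi+M'(w)E=0,\\[1mm]
\Re\e_k(w)\,E_k=-ik\widehat V(k)\,\pv\langle\xi_\tau,e^{-ikx}\rangle,\qquad k\in\K,\\[1mm]
\xi_0=M(w)^{1/2}\,\zeta,
\end{array}\right.
\end{equation}
where $\zeta$ is a standard white noise on $\T\times\R$, and the principal value refers to a symmetric cutoff at large $|u|$. We solve it along characteristics, in a class of solutions with logarithmic growth in $u$ that we call \emph{tame} (Definitions~\ref{def:tame} and~\ref{def:sol}). Let $Z_{0,\tau}=(X_{0,\tau},U_{0,\tau})$ be the flow of the solution provided by Theorem~\ref{th:limit} below, and set
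\begin{equation}\label{eq:D}
D(\tau,w):=\frac1{2\tau}\,\E\int_{\T\times[0,1]}\big(U_{0,\tau}(x,u)-u\big)^2\,dx\,du.
\end{equation}
Throughout, $\theta:=1/4000$; we have not optimized the exponents.

\begin{theor}[Tagged particle on the critical timescale]\label{th:main}
Let $\beta>0$ be arbitrary, and assume that
\begin{itemize}
\item $V\in C^\infty(\T)$ is even and $\widehat V\ge0$;
\item $f^\circ$ is a probability density and $f^\circ/M$ is bounded and of class $C^2$.
\end{itemize}
Then $D$ is finite and extends to a continuous function on $[0,\infty)\times\R$ with $D(0,\cdot)=D_\beta$. For all $\phi\in C^\infty_c(\R)$ and $1\le t\le N^{1/3}(\log N)^{1/4}$,
\begin{multline}\label{eq:main}
\bigg|\frac Nt\int_\R\phi\,(f_N^t-f^\circ)\,dv+\int_\R\phi'\,D\big(tN^{-1/3},v\big)(\partial_vf^\circ+\beta vf^\circ)\,dv\bigg|\\
\lesssim_{\phi,f^\circ}(\log N)^4\big(t^{-1/2}+N^{-\theta/2}\big).
\end{multline}
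In particular, in $\Dc'((0,\infty)\times\R)$,
\[\lim_{N\uparrow\infty}N(\partial_tf_N^t)|_{t=N^r\tau}=
\begin{cases}\partial_v\big(D_\beta(v)(\partial_vf^\circ+\beta vf^\circ)\big),&0<r<\frac13,\\[1mm]
\partial_v\big(\partial_\tau(\tau D(\tau,v))\,(\partial_vf^\circ+\beta vf^\circ)\big),&r=\frac13.\end{cases}\]
\end{theor}

The main point is the case $r=\frac13$, with no restriction on $\tau$. It rests on the convergence of the whole fluctuation field. Let $\Pb_N$ be the Gibbs measure of all $N+1$ particles, and let $\Pb_N^w$ be $\Pb_N$ conditioned on $v_0(0)\in[w,w+\eta]$.

\begin{theor}[Vlasov equation with white noise data]\label{th:limit}
Let $V$ and $\beta$ be as above and let $w\in\R$.
\begin{enumerate}[(i)]
\item For almost every $\zeta$, equation~\eqref{eq:limit} has a unique global tame solution. For every $\tau\ge0$, $\xi_\tau$ has the law of $\xi_0$.
\item Under $\Pb_N$ or $\Pb_N^w$, the particle system can be coupled with a white noise $\zeta$ independent of $z_0(0)$ so that the following holds. For $\psi\in C^\infty_c(\T\times\R)$, with probability $1-O(N^{-\theta})$,
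\[\sup_{\tau\le(\log N)^{1/4}}\Big(|\langle\xi_\tau^N-\xi_\tau,\psi\rangle|+\sup_{\T\times[-1,1]}|Z^N_{0,\tau}-Z_{0,\tau}|\Big)\lesssim_\psi N^{-\theta},\]
where $Z^N$ is the flow of $E^N$. In particular, under $\Pb^w_N$ the rescaled trajectory $z_0(\cdot)$ converges in law to the characteristic of~\eqref{eq:limit} issued from an independent uniform point of $\T\times[0,1]$.
\end{enumerate}
\end{theor}

These results have limits. They do not reach the kinetic timescale $t\sim N$, and we do not evaluate $D(\tau,w)$ for $\tau>0$ or study it as $\tau\uparrow\infty$. We ask for more smoothness than~\cite{DSR}. In dimension $d\ge2$ we only cover potentials that are sums of functions of one coordinate (Appendix~\ref{app}).

Equations of the form~\eqref{eq:limit} with regular data are known in plasma physics as single-wave or critical-layer models~\cite{OWM,BMT}. Flandoli~\cite{Fla} constructed white noise solutions of the two-dimensional Euler equation from point vortices, by compactness and without uniqueness. The use of an invariant measure to iterate a local theory goes back to Lanford~\cite{Lan} and Bourgain~\cite{Bou}.

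\medskip\noindent
{\bf Outline of the paper.}
Section~\ref{sec:mild} defines characteristics for rough fields and puts both the particle system and~\eqref{eq:limit} in mild form. Section~\ref{sec:heur} explains the strategy. Section~\ref{sec:apriori} derives a priori bounds on the particle system from the invariance of $\Pb_N$. Section~\ref{sec:stab} proves a deterministic stability estimate, which is the core of the paper. Section~\ref{sec:lim} couples the initial data with white noise and proves the two theorems.

\bigskip\noindent
{\bf Notation.}
\begin{enumerate}[$\bullet$]
\item The velocity $w$ stays in a fixed compact set. Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend on $V$, $\beta$ and this set. The parameters $N,R$ are large, and $R^{o(1)}$ stands for a quantity bounded by $C_\epsilon R^\epsilon$ for every $\epsilon>0$.
\item $L:=\log N$, $T_N:=L^{1/4}$, $K_R:=(\log R)^{2/3}$, $\kappa:=M'(w)$, $W_k:=-ik\widehat V(k)/\e_k(w)$, and $\langle a\rangle:=(1+a^2)^{1/2}$. Adding a constant to $V$, we assume $\widehat V(0)=0$.
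\item For $h$ of mean zero on $\T$, we set $h_k:=\int_\T he^{-ikx}dx$ and $\|h\|:=\sum_{k\in\K}|k|^5|h_k|$. This norm controls the $C^5$ norm.
\item The \emph{cells} are $Q_n:=\T\times[n-1,n+1]$, $n\in\Z$. We fix $\chi\in C^\infty_c((-1,1))$ such that the functions $\chi_n(u):=\chi(u-n)$ sum to $1$, and we set
\[\|\xi\|_{j,n}:=\sup\{|\langle\xi,\psi\rangle|:\operatorname{supp}\psi\subset Q_n,\ \|\psi\|_{C^j}\le1\}.\]
\end{enumerate}

\section{Rough transport and mild formulation}\label{sec:mild}
The limiting field is only a distribution in time. In this section, which is deterministic, we define its characteristics and reduce the dynamics to an equation for the field.

\subsection{Characteristics}
A \emph{field} is a distribution $E=\partial_\tau A$, where $A(\tau,\cdot)$ is real, has mean zero, and is continuous in $\tau\ge0$ for the norm $\|\cdot\|$. For $c\in\R$ and $s\le\tau$ we define, by integration by parts in $r$,
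\[A^c_{s,\tau}(y):=\int_s^\tau E(r,y+cr)\,dr,\qquad\text{that is,}\quad(A^c_{s,\tau})_k=\int_s^\tau e^{ikcr}E_k(r)\,dr.\]
The flow $Z_{s,r}(x,u)=(X_{s,r},U_{s,r}):=(y_r+cr,\ \dot y_r+c)$ is defined by solving
\begin{equation}\label{eq:gauge}
\dot y=p+A^c_{s,r}(y),\qquad\dot p=-\partial_yA^c_{s,r}(y)\big(p+A^c_{s,r}(y)\big),\qquad(y_s,p_s)=(x-cs,u-c).
\end{equation}
This system has Hamiltonian $\frac12(p+A^c_{s,r}(y))^2$ and grows linearly in $p$. Hence $Z_{s,r}$ is globally defined and preserves area. Taking $c=0$, we see that it is of class $C^4$ and depends continuously on $A$, locally in $C^4$. If $E$ is continuous, then~\eqref{eq:gauge} is equivalent to $\ddot X=E(r,X)$. By mollification in time, for every field the flow is therefore independent of $c$ and satisfies $Z_{r,\tau}\circ Z_{s,r}=Z_{s,\tau}$. We write
\[Y_{s,r}:=X_{s,r}-x-u(r-s),\qquad\dot Y_{s,r}:=\partial_rY_{s,r}=U_{s,r}-u.\]

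\begin{lem}[Short-time flow]\label{lem:flow}
Let $K\ge1$, $n\in\Z$ and $s\le\tau\le s+\frac1K$. Let $E,\tilde E$ be fields with $\|A^n_{s,r}\|,\|\tilde A^n_{s,r}\|\le K$ for $r\in[s,\tau]$, and set $a(r):=\|A^n_{s,r}-\tilde A^n_{s,r}\|$. Then, for $r\in[s,\tau]$,
\begin{gather*}
\|\dot Y_{s,r}\|_{C^4(Q_n)}+K\|Y_{s,r}\|_{C^4(Q_n)}\lesssim K,\\
\|\dot Y_{s,r}-\dot{\tilde Y}_{s,r}\|_{C^3(Q_n)}+K\|Y_{s,r}-\tilde Y_{s,r}\|_{C^3(Q_n)}\lesssim a(r)+K\int_s^ra.
\end{gather*}
\end{lem}

\begin{proof}
Take $c=n$. With the time $K(r-s)\in[0,1]$ and the unknowns $(y,p/K)$, system~\eqref{eq:gauge} keeps its form, with $A^n_{s,r}$ replaced by $A^n_{s,r}/K$. Initially $|p/K|\le1$. On bounded sets the vector field is bounded in $C^4$, and the two vector fields differ by $O(a/K)$ in $C^3$. By Gronwall's lemma, the displacement of $(y,p/K)$ is bounded in $C^4(Q_n)$, and the two solutions differ by $O(\int_s^ra)$ in $C^3(Q_n)$. It remains to use
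\begin{equation}\label{eq:Ydot}
\dot Y_{s,r}=p_r-p_s+A^n_{s,r}(y_r).\qedhere
\end{equation}
\end{proof}

A \emph{background} is a smooth function $m(u)$ with $|m'|\le\|M'\|_{L^\infty}$. A \emph{pair} $(E,\xi)$ over $m$ consists of a field and of distributions $\xi_\tau$ of order at most $4$ such that $\xi_\tau+m$ is transported by the flow. Since area is preserved, this means that for $s\le\tau$ and $\psi\in C^4_c$,
\begin{equation}\label{eq:transport}
\langle\xi_\tau,\psi\rangle=\langle\xi_s,\psi(Z_{s,\tau})\rangle+\int\psi(Z_{s,\tau})\big(m(u)-m(U_{s,\tau})\big)\,dz.
\end{equation}
The particle system $(E^N,\xi^N)$ is a pair over $m^N$. The first line of~\eqref{eq:limit} is understood to mean that $(E,\xi)$ is a pair over $m(u)=\kappa u$.

\begin{defin}\label{def:tame}
A pair is \emph{$R$-tame on $[0,T]$} if for all $n\in\Z$ and $0\le s\le\tau\le T$, with $K=K_{R+|n|}$,
\[\|\xi_\tau\|_{3,n}\le K,\qquad\text{and}\qquad\|A^n_{s,\tau}\|\le K^{4/3}(\tau-s)^{1/3}\quad\text{if }\tau-s\le\tfrac1K.\]
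It is then $R'$-tame for all $R'\ge R$. It is \emph{tame} if for every $T$ it is $R$-tame on $[0,T]$ for some $R$.
\end{defin}

\begin{lem}[Flow of a tame pair]\label{lem:tame}
For an $R$-tame pair on $[0,T]$ and $I=[s,s+1]\cap[0,T]$, the map $r\mapsto Y_{s,r}$ is bounded in $C^{4/3}(I;C^3(Q_n))$ by $(R+|n|)^{o(1)}$.
\end{lem}

\begin{proof}
Set $\bar R:=R+|n|$ and $K:=K_{2\bar R}$. Cut $I$ into at most $K+1$ intervals of length at most $\frac1K$. On each of them Lemma~\ref{lem:flow} applies in all cells $Q_{n'}$ with $|n'-n|\le\bar R$, and velocities change by $O(K)$. Trajectories issued from $Q_n$ thus stay in these cells. By the chain rule, the derivatives of $Z_{s,r}$ of order $1$ to $4$ are bounded on $Q_n$ by $(CK)^{CK}=\bar R^{o(1)}$. The regularity in time follows from~\eqref{eq:gauge}, \eqref{eq:Ydot} and $\|A^n_{r,r'}\|\lesssim K^2|r'-r|^{1/3}$.
\end{proof}

\subsection{Mild formulation}
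The contribution of the background to the spatial density is computed along the images of the circles $\{u=\text{const}\}$, as in the classical water-bag representation. Fix $s$, write $(X,U)=Z_{s,r}$ and $Y=Y_{s,r}$, and set
\[b_k(r,u):=\frac{ik}2\int_s^r\!\int_\T\dot Y_{s,r'}^2\,e^{-ik(x+Y_{s,r'})}(1+\partial_xY_{s,r'})\,dx\,dr'.\]

\begin{lem}\label{lem:bag}
For every field, $k\in\K$ and $u\in\R$,
\begin{equation}\label{eq:bag1}
-\int_\T\dot Ye^{-ikX}\partial_xX\,dx=-\int_s^re^{-iku(r-r')}E_k(r')\,dr'+e^{-iku(r-s)}b_k(r,u).
\end{equation}
Moreover, if $\gamma=\Gamma'\in C^\infty_c(\R)$, or if $\gamma=1$ and $(E,m)=(E^N,m^N)$, then
\begin{equation}\label{eq:bag2}
\int\gamma(U)e^{-ikX}m(u)\,dz=-\int m'(u)\big(\Gamma(U)-\Gamma(u)\big)e^{-ikX}\partial_xX\,dz.
\end{equation}
\end{lem}

\begin{proof}
For~\eqref{eq:bag1} we may assume that $E$ is continuous. Let $\omega$ denote the left-hand side. We have $\ddot Y=E(r,X)$ and $\partial_r(e^{-ikX}\partial_xX)=\partial_x(Ue^{-ikX})$, and $x\mapsto X$ winds once around $\T$. Therefore
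\[\partial_r\omega=-E_k-\int_\T\dot Y\,\partial_x\big((u+\dot Y)e^{-ikX}\big)dx=-E_k-iku\,\omega+\frac{ik}2\int_\T\dot Y^2e^{-ikX}\partial_xX\,dx.\]
Integrating from $\omega(s)=0$ gives~\eqref{eq:bag1}. Next, set $I(u):=\int_\T\Gamma(U)e^{-ikX}\partial_xX\,dx$. Since the Jacobian of the flow is $1$, we find $I'(u)=\int_\T\gamma(U)e^{-ikX}dx$. Since $\int_\T e^{-ikX}\partial_xX\,dx=0$, we may replace $\Gamma(U)$ by $\Gamma(U)-\Gamma(u)$ in $I$. Thus $mI$ vanishes at infinity, and~\eqref{eq:bag2} reads $\int mI'=-\int m'I$.
\end{proof}

For a pair over $m$, we define the source due to the cell $Q_n$ and its amplitude,
\begin{equation}\label{eq:rho}
\begin{gathered}
\rho^s_{k,n}(r):=\langle\xi_s,\chi_ne^{-ikX_{s,r}}\rangle+\int_\R m'(u)\chi_n(u)e^{-iku(r-s)}b_k(r,u)\,du,\\
\alpha^s_{k,n}(r):=e^{iknr}\rho^s_{k,n}(r).
\end{gathered}
\end{equation}
For an $R$-tame pair, Lemma~\ref{lem:tame} gives $\|\alpha^s_{k,n}\|_{C^{4/3}(I)}\le|k|^5(R+|n|)^{o(1)}$. Hence, for $\varphi$ smooth and compactly supported in the interior of $I$, and for integers $c\ne n$,
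\begin{equation}\label{eq:tail}
\Big|\int\varphi\,e^{ikcr}\rho^s_{k,n}\,dr\Big|\le|k|^5(R+|n|)^{o(1)}\Big(\frac{\|\varphi''\|_{L^1}}{|n-c|^2}+\frac{\|\varphi'\|_{L^1}}{|n-c|^{4/3}}\Big).
\end{equation}
Indeed, one integration by parts produces the terms $\varphi'\alpha$ and $\varphi\alpha'$. The first is integrated by parts again. For the second we write $\varphi(r)=\int_s^r\varphi'$ and use that $|\int_Je^{i\omega r}h\,dr|\lesssim|\omega|^{-1/3}\|h\|_{C^{1/3}}$ for intervals $J\subset I$ and $|\omega|\ge1$. In particular, $\sum_n\rho^s_{k,n}$ converges in the sense of distributions.

Fix an even $\gamma\in C^\infty_c(\R)$ equal to $1$ near $0$, and set $\gamma_\ell:=\gamma(\cdot/\ell)$.

\begin{defin}\label{def:sol}
A \emph{tame solution} of~\eqref{eq:limit} is a tame pair over $\kappa u$, with the prescribed $\xi_0$, for which the second line of~\eqref{eq:limit} holds in $\Dc'(0,\infty)$ with
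\[\pv\langle\xi_\tau,e^{-ikx}\rangle:=\lim_{\ell\uparrow\infty}\langle\xi_\tau,\gamma_\ell(u)e^{-ikx}\rangle.\]
\end{defin}

\begin{lem}[Mild formulation]\label{lem:mild}\mbox{}
\begin{enumerate}[(i)]
\item The particle system satisfies, for $r\ge s\ge0$,
\begin{equation}\label{eq:mildN}
E_k^N(r)+\int_s^rG^N_k(r-r')E^N_k(r')\,dr'=-ik\widehat V(k)\sum_n\rho^s_{k,n}(r),
\end{equation}
where $G^N_k(r):=\eta^{-1}e^{ikwr/\eta}G_k(r/\eta)$ and $G_k(t):=\widehat V(k)k^2t\,e^{-k^2t^2/2\beta}$.
\item For a tame pair over $\kappa u$, the principal value exists and does not depend on $\gamma$. The second line of~\eqref{eq:limit} is equivalent to
\begin{equation}\label{eq:mild}
E_k=W_k\sum_n\rho^s_{k,n}\quad\text{in }\Dc'(s,s+1),\qquad\text{for all }s\ge0,\ k\in\K.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
For (i), write $\langle\xi^N_r,e^{-ikx}\rangle=\langle\xi^N_s,e^{-ikX}\rangle+\int e^{-ikX}m^Ndz$ and apply Lemma~\ref{lem:bag} with $\Gamma(u)=u$. The resulting kernel $-ik\widehat V(k)\int(m^N)'(u)e^{-ikur}du$ equals $G_k^N(r)$.

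For (ii), let $\Gamma_\ell'=\gamma_\ell$. By transport and~\eqref{eq:bag2},
\[\langle\xi_r,\gamma_\ell e^{-ikx}\rangle=\langle\xi_s,\gamma_\ell(U)e^{-ikX}\rangle-\kappa\int\big(\Gamma_\ell(U)-\Gamma_\ell(u)\big)e^{-ikX}\partial_xX\,dz.\]
Replace $\gamma_\ell(U)$ by $\gamma_\ell(u)$, and $\Gamma_\ell(U)-\Gamma_\ell(u)$ by $\gamma_\ell(u)\dot Y$. By Lemma~\ref{lem:tame}, the error is a sum over $O(\ell)$ cells with $|n|\gtrsim\ell$ of terms $e^{-iknr}h_n(r)$, where $\|h_n\|_{C^{1/3}}\le\ell^{-1+o(1)}$. Against a test function in $r$ it contributes $\ell^{-1/3+o(1)}$. By~\eqref{eq:bag1}, what remains is the sum of the sources~\eqref{eq:rho} with $\chi_n$ replaced by $\gamma_\ell\chi_n$, minus
\[\kappa\int_s^r\ell\,\widehat\gamma\big(k\ell(r-r')\big)E_k(r')\,dr',\qquad\widehat\gamma(\omega):=\int\gamma(u)e^{-i\omega u}du.\]
The modified sources obey~\eqref{eq:tail} uniformly in $\ell$. As $\gamma$ is even, $\int_0^\infty\ell\,\widehat\gamma(k\ell r)\,dr=\pi/|k|$. Thus
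\[\pv\langle\xi_r,e^{-ikx}\rangle=\sum_n\rho^s_{k,n}-\frac{\pi\kappa}{|k|}E_k\qquad\text{in }\Dc'(s,s+1).\]
By~\eqref{eq:disp}, the last term restores the imaginary part of $\e_k(w)$. This number is nonzero by Lemma~\ref{lem:Penrose} below, and~\eqref{eq:mild} follows.
\end{proof}

\section{Heuristics and main difficulties}\label{sec:heur}
This section is informal and is not used in the proofs.

\subsection{The limit equation}
The rescaled fluctuation field solves
\[\partial_\tau\xi^N+u\,\partial_x\xi^N+E^N\partial_u\xi^N+M'(w+\eta u)E^N=0,\]
where the nonlinear term carries no small parameter. A cell contains about $\eta^{-2}$ particles of weight $\eta$, so $\xi^N_0$ is close to white noise. Particles far from the layer respond linearly and produce the factor $\Re\e_k(w)$, while Landau damping comes from the term $M'(w)E$ inside the layer. If $E\,\partial_u\xi$ is dropped, then $E$ is Gaussian and white in time, and one finds $D=D_\beta$. The Lenard--Balescu coefficient is thus the one given by the linearization of~\eqref{eq:limit}.

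\subsection{Main difficulties}
Three issues have to be handled.
\begin{enumerate}[$\bullet$]
\item The field is as rough as white noise in time. The change of variables~\eqref{eq:gauge} and identity~\eqref{eq:bag1} remove every product involving $E$ itself.
\item The limit lives on an infinite line of cells, and $Q_n$ acts on $Q_c$ with the non-summable strength $|n-c|^{-1}$. We recognize a discrete Hilbert transform and work in a weighted $\ell^2$ space where it is bounded.
\item White noise has no finite conserved quantity and is unbounded in $u$. We use the invariance of $\Pb_N$ to bound the first $R$ cells by $K_R$. Errors then grow by a factor $K_R^{CK_R\tau}=R^{o(1)}$, whereas they are initially as small as a power of $R$.
\end{enumerate}
The exponential growth in the last point confines the method to times below $N^{1/3}\log N$. In dimension $d\ge2$, each resonant layer contains a diverging number of cells, and the stability estimate would need cancellations between them.

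\section{A priori estimates on the particle system}\label{sec:apriori}
Here $(E,\xi)=(E^N,\xi^N)$. For $k\in\K$, $c\in\Z$ and $0\le h\le1$, set
\[\psi_{k,c,h}(x,u):=e^{-ikx}\int_0^he^{ik(c-u)r}dr.\]

\begin{prop}\label{prop:apriori}
There is an event $\mathcal G_N$ with $\Pb_N(\mathcal G_N^c)\le N^{-10}$ on which the following hold for all $n,c\in\Z$, $k\in\K$ and $0\le s\le\tau\le L$, with $h:=\tau-s$.
\begin{enumerate}[(i)]
\item $\|\xi_\tau\|_{2,n}\lesssim\sqrt L\,\langle n/N\rangle^{-1}$.
\item $\|A^n_{s,\tau}\|+\sup_{\T\times\R}|\dot Y_{s,\tau}|\lesssim\sqrt{hL}+hL^{5/4}$.
\item If $h\le1$, then
\[\Big|\int_s^\tau e^{ikcr}\Big(E_k-W_k\sum_n\rho^s_{k,n}\Big)dr\Big|\lesssim\widehat V(k)\big(\sqrt{\eta L}+\eta|c|L^{5/4}\big).\]
\item If $\tau\le L^{-2}$ and $(x,u)\in Q_0$, then
\[\dot Y_{0,\tau}(x,u)=\sum_{k\in\K}W_ke^{ikx}\langle\xi_0,\psi_{k,0,\tau}\rangle+O\big(L^2\tau^{3/2}+\sqrt{\eta L}\big).\]
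\end{enumerate}
\end{prop}

Since $\Pb_N(v_0\in[w,w+\eta])\gtrsim\eta$, we also have $\Pb^w_N(\mathcal G_N^c)\le N^{-9}$.

\subsection{Linear stability}
The following form of the Penrose condition holds at every temperature.

\begin{lem}\label{lem:Penrose}
The kernel $G_k$ has a resolvent kernel that is bounded in $L^1(\R^+)$ uniformly in $k$. Moreover,
\[\e_k(v)=1+\int_0^\infty G_k(t)e^{ikvt}dt,\qquad|\e_k(v)|\gtrsim1,\qquad|\partial_v\e_k(v)|\lesssim\widehat V(k).\]
\end{lem}

\begin{proof}
For $\Im\omega>0$ we compute
\[1+\int_0^\infty G_k(t)e^{i\omega t}dt=1+\beta\widehat V(k)F(\omega/k),\qquad F(z):=\int_\R\frac{v\,M(v)}{v-z}\,dv.\]
The Plemelj formula gives the expression for $\e_k$, and the bound on $\partial_v\e_k$ follows from it. If $z\notin\R$ and $\Im F(z)=0$, then $\int v|v-z|^{-2}M=0$, so $F(z)=\int v^2|v-z|^{-2}M\ge0$. The boundary values on $\R$ have imaginary part $\pm\pi zM(z)$, which vanishes only at $z=0$, where $F=1$. Hence $1+\beta\widehat V(k)F(\omega/k)$ has no zero in $\{\Im\omega\ge0\}$. By the Paley--Wiener theorem~\cite[Chapter~2, Theorem~4.1]{GLS}, an $L^1(\R^+)$ kernel with this property has a resolvent kernel in $L^1(\R^+)$. The bound is uniform because $\|G_k\|_{L^1}=\beta\widehat V(k)\le\frac12$ for all but finitely many $k$. It also bounds $1/|\e_k|$.
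\end{proof}

\subsection{Proof of Proposition~\ref{prop:apriori}}\mbox{}

\step1 Bounds from equilibrium.\\
Since $\widehat V\ge0$, the potential energy $\frac1{2N}\sum_{j\ne l}V(x_j-x_l)$ is at least $-V(0)$. It has mean zero for independent uniform positions. By Jensen's inequality,
\begin{equation}\label{eq:dens}
\Pb_N\le e^{\beta V(0)}\,(dx\,M(v)dv)^{\otimes(N+1)}.
\end{equation}
Moreover, $\Pb_N$ is invariant under the dynamics and under translations. Bernstein's inequality then gives, for fixed $\tau$, $\psi$ and $q\ge1$, with probability at least $1-N^{-q}$,
\begin{equation}\label{eq:Bern}
|\langle\xi_\tau,\psi\rangle|\lesssim_q\sqrt L\,\|\psi\|_{L^2}+\eta L\|\psi\|_{L^\infty}.
\end{equation}
We also discard the event that some $|v_j(0)|$ exceeds $N^{1/3}$. As forces are bounded, all particles then satisfy $|u|\le N/2$ up to time $\tau=L$.

Fix $\tilde\chi\in C^\infty_c((-2,2))$ with $0\le\tilde\chi\le1$ and $\tilde\chi=1$ on $[-1,1]$, and set
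\begin{equation}\label{eq:enu}
e_{n,\nu}(z):=\tilde\chi(u-n)e^{i\nu\cdot z},\qquad\nu\in2\pi\Z\times\tfrac\pi2\Z.
\end{equation}
We apply~\eqref{eq:Bern} to $e_{n,\nu}$ with $|n|,|\nu|\le N$, and to $\psi_{k,c,h}$ with $|k|\le N$, $|c|\le N^3$ and $N^{-2}\le h\le1$. Note that $\|\psi_{k,c,h}\|_{L^2}^2=2\pi h/|k|$ and $\|\psi_{k,c,h}\|_{L^\infty}\le h$. These pairings are $N^C$-Lipschitz in $(\tau,h)$. A union bound over a grid of polynomial size therefore makes~\eqref{eq:Bern} hold for all of them at all times $\tau\le L$. This defines $\mathcal G_N$.

A function $\psi\in C^2$ supported in $Q_n$ has a Fourier expansion $\sum_\nu c_\nu e_{n,\nu}$ with $\sum|c_\nu|\lesssim\|\psi\|_{C^2}$ and $\sum_{|\nu|>N}|c_\nu|\lesssim N^{-1}\|\psi\|_{C^2}$. The total variation of $\xi_\tau$ is $O(N)$. This proves~(i) for $|n|\le N$. For $|n|>N$ we have $\xi_\tau=-m^N$ on $Q_n$, and (i) is clear. In the same way,
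\begin{equation}\label{eq:free}
|\langle\xi_s,\psi_{k,c,h}\rangle|\lesssim|k|\sqrt{hL}\qquad\text{for all }k\in\K,\ c\in\Z,\ h\le1.
\end{equation}
Here the cases $|k|>N$ and $h<N^{-2}$ follow from the total variation bound. For $|c|>N^3$ we also use $|\psi_{k,c,h}|\lesssim\min(h,N^{-3})$ on $\{|u|\le N\}$, and that $m^N$ has mass at most $1$ elsewhere.

\step2 Proof of (ii).\\
Fix $s$ and set $\mu(h):=\sup_{c\in\Z}\sup_{s\le r\le s+h}\|A^c_{s,r}\|$. This function is continuous and $\mu(0)=0$. Assume $h\le1$ and $\mu(h)\le1$. Lemma~\ref{lem:flow} with $K=1$ and $\tilde E=0$ gives $\|\dot Y_{s,r}\|_{C^3(Q_n)}+\|Y_{s,r}\|_{C^3(Q_n)}\lesssim\mu(h)$ for all $n$.

Let $\alpha'_{k,n}$ be the difference between $\alpha^s_{k,n}$ and the same expression with $Y=0$. By (i) and $|(m^N)'(u)|\lesssim\langle u/N\rangle^{-1}$,
\[\alpha'_{k,n}(s)=0,\qquad|\partial_r\alpha'_{k,n}|\lesssim|k|^5\sqrt L\,\mu(h)\langle n/N\rangle^{-1}.\]
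We integrate by parts in $r$ and use $\sum_n\langle n-c\rangle^{-1}\langle n/N\rangle^{-1}\lesssim L$. For $\tau\in[s,s+h]$, this yields
\begin{equation}\label{eq:S}
S_k(\tau):=\int_s^\tau e^{ikcr}\sum_n\rho^s_{k,n}\,dr=e^{ikcs}\langle\xi_s,\psi_{k,c,\tau-s}\rangle+O\big(|k|^5hL^{3/2}\mu(h)\big).
\end{equation}
By~\eqref{eq:mildN}, the function $a_k(\tau):=(A^c_{s,\tau})_k$, extended by $0$ for $\tau<s$, solves
\begin{equation}\label{eq:Volt}
a_k(\tau)+\int_0^\infty G_k^N(r)e^{ikcr}a_k(\tau-r)\,dr=-ik\widehat V(k)S_k(\tau).
\end{equation}
Rescaling and modulating a kernel do not change the $L^1$ norm of its resolvent. Lemma~\ref{lem:Penrose}, \eqref{eq:free} and~\eqref{eq:S} thus give
\[\mu(h)\le C\sqrt{hL}+ChL^{3/2}\mu(h).\]
By continuity, $\mu(h)\le2C\sqrt{hL}<1$ for all $h\le h_0:=(2C)^{-1}L^{-3/2}$. This is (ii) for $h\le h_0$. For larger $h$, we add up $O(h/h_0)$ such increments.

\step3 Proof of (iii) and (iv).\\
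In~\eqref{eq:Volt}, replace $a_k(\tau-r)$ by $a_k(\tau)$. By (ii), the error is at most
\[C\int_0^\infty|G_k^N(r)|\big(\sqrt{rL}+rL^{5/4}\big)dr\lesssim\widehat V(k)\sqrt{\eta L}.\]
The left-hand side becomes $\e_k(w+\eta c)a_k(\tau)$, so (iii) follows from Lemma~\ref{lem:Penrose} and~(ii). For $\tau\le L^{-2}$ and $(x,u)\in Q_0$, equations~\eqref{eq:gauge} and~\eqref{eq:Ydot} give $\dot Y_{0,\tau}=A^0_{0,\tau}(x)+O(\tau\mu(\tau))$. Together with (iii) and~\eqref{eq:S}, this proves (iv).\qed

\section{Stability of approximate solutions}\label{sec:stab}
A single estimate will give existence, uniqueness and convergence. It applies to the following class.

\begin{defin}\label{def:app}
An \emph{$R$-approximate solution on $[0,T]$} is an $R$-tame pair on $[0,T]$, over a background with $|m'-\kappa|\le R^{-1}$ on $[-2R,2R]$, such that
\[\Big|\int\varphi\,e^{ikcr}\Big(E_k-W_k\sum_n\rho^s_{k,n}\Big)dr\Big|\le|k|^{-7}R^{-1}\|\varphi'\|_{L^1}\]
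for all $k\in\K$, all integers $|c|\le R$, all $s\in[0,T)$ and all $\varphi\in C^\infty_c((s,\min(s+1,T)))$.
\end{defin}

By Lemma~\ref{lem:mild}, a tame solution is an $R$-approximate solution on any given $[0,T]$ for all large $R$. For the particle system we use an elementary fact: for any given $C$, if $K$ is large, $h\le\frac1K$ and $\Lambda\le C(K^{3/2}+|\log h|)$, then
\begin{equation}\label{eq:elem}
C\big(\sqrt{h\Lambda}+h\Lambda^{5/4}\big)\le K^{4/3}h^{1/3}.
\end{equation}
This holds because $hK^{15/8}\le K^{29/24}h^{1/3}$ and $\frac{29}{24}<\frac43$. Items (i)--(iii) of Proposition~\ref{prop:apriori} then give the following.

\begin{cor}\label{cor:app}
On $\mathcal G_N$, the pair $(E^N,\xi^N)$ is an $R$-approximate solution on $[0,L]$ for all $N^{1/200}\le R\le N^{1/100}$.
\end{cor}

\begin{prop}[Stability]\label{prop:stab}
Let $R$ be large and $T\le(\log R)^{3/10}$. Let $(E,\xi)$ and $(\tilde E,\tilde\xi)$ be $R$-approximate solutions on $[0,T]$, with $\|\xi_0-\tilde\xi_0\|_{4,n}\le2R^{-1}$ for $|n|\le R$. Then, for $|n|\le R^{1/20}$ and $0\le s\le\tau\le T$,
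\[\|\xi_\tau-\tilde\xi_\tau\|_{4,n}+\|A^n_{s,\tau}-\tilde A^n_{s,\tau}\|+\sup_{Q_0}|Z_{0,\tau}-\tilde Z_{0,\tau}|\le R^{-1/40}.\]
\end{prop}

\begin{proof}
We denote by $\Delta$ the difference between quantities attached to the two pairs. Set $K:=K_{4R}$ and $\delta:=c_1/K$, with $c_1\in(0,1)$ a small constant fixed in Step~3. For sequences indexed by $|n|\le R$, set
\[|h|_*^2:=\sum_{|n|\le R}\langle n\rangle^{-9/10}|h_n|^2.\]
On a time window $[s,s+\delta]\cap[0,T]$, we consider
\[a_n(r):=\|\Delta A^n_{s,r}\|,\qquad\mathfrak a:=\sup_r|a(r)|_*,\qquad\mathfrak x(\tau):=\big|(\|\Delta\xi_\tau\|_{4,n})_n\big|_*.\]
Lemma~\ref{lem:flow} applies on this window in all cells with $|n|\le3R$. The right-hand side of its second estimate is $a_n^\sharp(r):=a_n(r)+K\int_s^ra_n$, and $|a^\sharp(r)|_*\le2\mathfrak a$.

\step1 Properties of the norm.\\
Set $\mathfrak e:=R^{-1/17}$. A sequence bounded by $R^{-1/9}$ has norm $O(R^{1/20-1/9})\le\mathfrak e$. Call $n$ \emph{interior} if $|n|\le R-\sqrt R$. A sequence that is bounded by $CK$ and vanishes at interior indices has norm $O(KR^{1/4-9/20})\le\mathfrak e$.

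The discrete Hilbert transform $h\mapsto(\sum_{n\ne c}\frac{h_n}{c-n})_c$ is bounded on $\ell^2(\Z)$ with weight $\langle n\rangle^{-a}$ whenever $|a|<1$~\cite{HMW}. For an interval $J$ of length at most $1$, the operator
\[(H_Jh)_c:=\sum_{|n|\le R}h_n\int_Je^{ik(c-n)r}dr\]
is the sum of a diagonal term and two modulated Hilbert transforms. Hence
\begin{equation}\label{eq:Hilbert}
|H_Jh|_*\lesssim|h|_*\qquad\text{uniformly in }J,\ k,\ R.
\end{equation}

\step2 Localization of the field equation.\\
Let $\tau$ belong to the window and set $\lambda:=R^{-3/8}$. Fix a probability density $\vartheta\in C^\infty_c((0,1))$, and let $\varphi$ be the average over $t\sim\vartheta$ of the indicator functions of $[s+\lambda t,\tau-\lambda t]$. If $\tau-s\le2\lambda$, take $\varphi=0$ instead. Then $\|\varphi'\|_{L^1}\le2$ and $\|\varphi''\|_{L^1}\lesssim\lambda^{-1}$. Let $c$ be interior. By tameness,
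\[\Big\|A^c_{s,\tau}-\int\varphi(r)E(r,\cdot+cr)\,dr\Big\|\lesssim K^{4/3}\lambda^{1/3}=R^{-1/8+o(1)}.\]
By~\eqref{eq:tail},
\[\sum_{|n|>R}\Big|\int\varphi\,e^{ikcr}\rho^s_{k,n}\,dr\Big|\le|k|^5R^{o(1)}\big(R^{3/8}R^{-1/2}+R^{-1/6}\big)=|k|^5R^{-1/8+o(1)}.\]
As $W_k$ decays faster than any power, Definition~\ref{def:app} for both pairs yields
\[a_c(\tau)\le\sum_{k\in\K}|k|^5|W_k|\,\Big|\sum_{|n|\le R}\int\varphi\,e^{ik(c-n)r}\Delta\alpha^s_{k,n}(r)\,dr\Big|+R^{-1/9}.\]
For the other indices, $a_c(\tau)\le2K$. With $\varphi$ replaced by the indicator of an interval $J\subset[s,\tau]$, the inner sum is the $c$-th entry of
\[H_J\Delta\alpha_k^s(s)+\int_s^\tau H_{J\cap[r,\infty)}\,\partial_r\Delta\alpha_k^s(r)\,dr.\]
Averaging over $J$ and using Step~1, we obtain
\begin{equation}\label{eq:a1}
\mathfrak a\lesssim\sum_{k\in\K}|k|^5|W_k|\Big(|\Delta\alpha^s_k(s)|_*+\int|\partial_r\Delta\alpha^s_k(r)|_*\,dr\Big)+\mathfrak e,
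\end{equation}
where the integral is over the window.

\step3 Estimate on the field: $\mathfrak a\lesssim\mathfrak x(s)+\mathfrak e$.\\
With $\psi_r:=\chi_ne^{-ik(x+(u-n)(r-s)+Y_{s,r})}$, definition~\eqref{eq:rho} reads
\[e^{-ikns}\alpha^s_{k,n}(r)=\langle\xi_s,\psi_r\rangle+\int m'\chi_ne^{-ik(u-n)(r-s)}b_k(r,u)\,du.\]
In particular, $|\Delta\alpha^s_{k,n}(s)|\lesssim|k|^4\|\Delta\xi_s\|_{4,n}$. Since $\partial_r\psi_r=-ik(u-n+\dot Y)\psi_r$, Lemma~\ref{lem:flow} gives, on $Q_n$,
\begin{align*}
\|\partial_r\psi_r\|_{C^4}&\lesssim|k|^5K,&\|\Delta\partial_r\psi_r\|_{C^3}&\lesssim|k|^5a_n^\sharp(r),\\
|\partial_rb_k|&\lesssim|k|K^2,&|\Delta\partial_rb_k|&\lesssim|k|^2Ka_n^\sharp(r).
\end{align*}
Using $\|\tilde\xi_s\|_{3,n}\le K$, $|\Delta m'|\le2R^{-1}$ and $b_k(s,\cdot)=0$, we deduce
\[|\partial_r\Delta\alpha^s_{k,n}(r)|\lesssim|k|^5K\Big(\|\Delta\xi_s\|_{4,n}+a_n^\sharp(r)+\int_s^ra_n^\sharp+KR^{-1}\Big).\]
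As $K\delta=c_1$, inequality~\eqref{eq:a1} becomes $\mathfrak a\le C(\mathfrak x(s)+c_1\mathfrak a+\mathfrak e)$. The claim follows for $c_1$ small.

\step4 Estimate on the density.\\
Let $n$ be interior, and let $\psi$ be supported in $Q_n$ with $\|\psi\|_{C^4}\le1$. By Lemmas~\ref{lem:flow} and~\ref{lem:tame}, only cells $Q_{n'}$ with $|n'-n|\le CK$ can meet the preimage of $Q_n$ under $Z_{s,\tau}$ or $\tilde Z_{s,\tau}$. On these cells,
\begin{gather*}
\|\psi(Z_{s,\tau})\|_{C^4}\le K^C,\qquad\|\Delta(\psi(Z_{s,\tau}))\|_{C^3}\le K^Ca^\sharp_{n'}(\tau),\\
m(u)-m(U_{s,\tau})=-\kappa\dot Y_{s,\tau}+O(K/R).
\end{gather*}
Subtracting the two identities~\eqref{eq:transport} gives
\[\|\Delta\xi_\tau\|_{4,n}\le K^C\sum_{|n'-n|\le CK}\big(\|\Delta\xi_s\|_{4,n'}+a^\sharp_{n'}(\tau)+R^{-1}\big).\]
The weights of $n$ and $n'$ are comparable up to $K^C$. For the other indices, $\|\Delta\xi_\tau\|_{4,n}\le2K$. By Steps~1 and~3, we get $\mathfrak x(\tau)\le K^C(\mathfrak x(s)+\mathfrak e)$ throughout the window.

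\step5 Iteration.\\
We have $\mathfrak x(0)\le\mathfrak e$, and $[0,T]$ is covered by $O(1+KT)$ windows. Since
\[(1+KT)\log K\lesssim(\log R)^{29/30}\log\log R=o(\log R),\]
we find that $\mathfrak x$ and $\mathfrak a$ are at most $R^{-1/17+o(1)}$ on all windows. For $|n|\le R^{1/20}$, removing the weight costs $O(R^{9/400})$, and $\frac1{17}-\frac9{400}>\frac1{30}$. Adding up the windows, the first two terms in the statement are thus $O(R^{-1/30})$.

Finally, trajectories issued from $Q_0$ stay in $\{|u|\lesssim K^2(1+T)\}$. On each window, Lemma~\ref{lem:flow} shows that the distance between the two trajectories is multiplied by at most $CK$ and increased by $O(R^{-1/30})$. It is therefore at most $R^{-1/30+o(1)}$.
\end{proof}

\section{Passage to the limit}\label{sec:lim}
We couple all particle systems with one white noise and deduce from Proposition~\ref{prop:stab} that they form a Cauchy sequence. Theorem~\ref{th:main} is then obtained by reversibility in Section~\ref{sec:proof-main}.

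\subsection{Coupling of the initial data}
We use Yurinskii's coupling~\cite[Chapter~10, Theorem~10]{Pol}. Let $S$ be a sum of independent centered random vectors in $\R^q$ whose third absolute moments add up to $m_3$. For $\epsilon>0$ and $B:=m_3q\epsilon^{-3}$, it provides a centered Gaussian vector $S'$ with the covariance of $S$ such that
\[\Pb(|S-S'|>3\epsilon)\le CB(1+|\log B|/q).\]
We also use that centered Gaussian vectors with covariances $\Sigma,\Sigma'$ can be coupled with mean-square distance $\|\Sigma^{1/2}-\Sigma'^{1/2}\|_{\rm HS}^2\le\operatorname{tr}|\Sigma-\Sigma'|$, by the Powers--St{\o}rmer inequality~\cite{PS}.

For a function $\psi$ on $\T\times\R$, we write $\overline\psi(x):=\int_\R\psi(x,u)M(w+\eta u)\,du$.

\begin{lem}\label{lem:coupling}
Let $R=N^{1/100}$. Under $\Pb_N$ or $\Pb_N^w$, the initial configuration can be coupled with a standard white noise $\zeta$, independent of $z_0(0)$, so that with probability $1-O(R^{-1})$,
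\[\|\xi_0^N-M(w)^{1/2}\zeta\|_{4,n}\le R^{-1}\qquad\text{for all }|n|\le R.\]
\end{lem}

\begin{proof}
With the notation~\eqref{eq:enu}, we have $\|\xi\|_{4,n}^2\lesssim\sum_\nu\langle\nu\rangle^{-8}|\langle\xi,e_{n,\nu}\rangle|^2$. For $\zeta$ and, by~\eqref{eq:dens}, for $\xi_0^N$, these coefficients have bounded second moments. The terms with $|\nu|>R$, summed over $|n|\le R$, thus have expectation $O(R^{-5})$, and Markov's inequality disposes of them.

Let $\psi_1,\dots,\psi_q$, with $q\lesssim R^3$, be the real and imaginary parts of the remaining $e_{n,\nu}$. It suffices to couple $S:=(\langle\xi^N_0,\psi_a\rangle)_a$ with $(M(w)^{1/2}\langle\zeta,\psi_a\rangle)_a$ at distance $O(R^{-3})$. Condition on all positions and on $v_0$. The velocities $v_1,\dots,v_N$ are then independent and Maxwellian. By~\eqref{eq:dens} and Hoeffding's inequality, outside an event of probability $N^{-1}$,
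\[\Big|\frac1N\sum_{j=1}^N\overline\psi(x_j)-\int_\T\overline\psi\,\Big|\lesssim\sqrt{L/N}\qquad\text{for all }\psi\in\{\psi_a,\ \psi_a\psi_b\}.\]
Since $N\eta^3=1$, the conditional mean of $S_a$ is then
\[\eta\psi_a(z_0)+\eta^2\sum_{j=1}^N\overline{\psi_a}(x_j)-\eta^{-1}\int_\T\overline{\psi_a}=O(\sqrt{\eta L}),\]
and the conditional covariance of $S_a,S_b$ is
\[\frac1N\sum_{j=1}^N\Big(\overline{\psi_a\psi_b}(x_j)-\eta\,\overline{\psi_a}(x_j)\overline{\psi_b}(x_j)\Big)=M(w)\int\psi_a\psi_b\,dz+O(\eta R).\]
Each particle lies in $\{|u|\le R+2\}$ with probability $O(\eta R)$, so $m_3\lesssim q^{3/2}\eta R$. With $\epsilon=R^{-3}$, Yurinskii's coupling has $B\lesssim\eta R^{18}$. Correcting the covariance costs $O(q^2\eta R)=O(\eta R^7)$ in mean square, and the mean has norm $O(\sqrt{q\eta L})\le R^{-3}$. As $\eta\le R^{-33}$, this gives the desired coupling with probability $1-O(R^{-1})$.

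On the exceptional event, take the Gaussian vector independent of $S$. Its law then does not depend on the conditioning. We complete it to a white noise by sampling from the conditional law of $\zeta$ given these coordinates.
\end{proof}

\subsection{Proof of Theorem~\ref{th:limit}}
Uniqueness follows from Proposition~\ref{prop:stab} by letting $R\uparrow\infty$. We prove the other claims in four steps.

\step1 Cauchy estimate.\\
Realize the couplings of Lemma~\ref{lem:coupling} for all $N$ on one probability space, with the same $\zeta$ and conditionally independently given $\zeta$. Let $\Omega_N$ be the event where $\mathcal G_N$ and the conclusion of that lemma hold, so that $\Pb(\Omega_N^c)\lesssim N^{-1/100}$. For $N\le N'\le2N$, we apply Corollary~\ref{cor:app} and Proposition~\ref{prop:stab} with $R=N^{1/100}$. On $\Omega_N\cap\Omega_{N'}$, for $|n|\le N^\theta$ and $s\le\tau\le T_N$, this gives
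\begin{equation}\label{eq:Cauchy}
\|\xi^N_\tau-\xi_\tau^{N'}\|_{4,n}+\|A^{N,n}_{s,\tau}-A^{N',n}_{s,\tau}\|+\sup_{Q_0}|Z^N_{0,\tau}-Z^{N'}_{0,\tau}|\le N^{-\theta},
\end{equation}
where $A^{N,n}$ is $A^n$ for the field $E^N$. By the Borel--Cantelli lemma, almost surely $\Omega_N$ holds for all large dyadic $N$. Along this sequence, $A^{N,n}$ and $\xi^N$ converge in the above norms, for each $n$ and locally uniformly in time. The flows converge locally in $C^4$. Passing to the limit in~\eqref{eq:transport}, the limit $(E,\xi)$ is a pair over $\kappa u$, and $\xi_0=M(w)^{1/2}\zeta$.

\step2 Uniform tameness.\\
Fix $T$. Take a large dyadic $N_0$ such that $T_{N_0}\ge T$ and $\Omega_N$ holds for all dyadic $N\ge N_0$. Given $n\in\Z$ and $0<h\le1$, let $N_1$ be the least dyadic integer above both $N_0$ and $(|n|+2+1/h)^{1/\theta}$. For $N_0\le N\le N_1$ we use Proposition~\ref{prop:apriori}(ii). For $N>N_1$ we compare with $N_1$ through~\eqref{eq:Cauchy}, at a cost $O(N_1^{-\theta})=O(h)$. In both cases,
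\[\|A^{N,n}_{s,s+h}\|\lesssim\sqrt{h\Lambda}+h\Lambda^{5/4},\qquad\Lambda:=\log N_1\lesssim\log(N_0+|n|)+|\log h|.\]
Next, mollifying the test function at scale $\lambda\le\frac12$ shows that
\[\|\xi\|_{3,n}\lesssim\max_{|n'-n|\le2}\big(\lambda\|\xi\|_{2,n'}+\lambda^{-1}\|\xi\|_{4,n'}\big).\]
With $\lambda=N^{-\theta/2}$, Proposition~\ref{prop:apriori}(i) and~\eqref{eq:Cauchy} give $\|\xi^{2N}_\tau-\xi^N_\tau\|_{3,n}\lesssim N^{-\theta/2}\sqrt{\log N}$ for dyadic $N\ge N_1$, which is summable. Taking $h=1$, we get $\|\xi^N_\tau\|_{3,n}\lesssim\sqrt{\log(N_0+|n|)}$ for all dyadic $N\ge N_0$. By~\eqref{eq:elem}, all these systems and their limit are $R$-tame on $[0,T]$ for one random $R$.

\step3 The limit is a solution.\\
For fixed $s,k,n$, the source $\rho^s_{k,n}$ of the particle system converges locally uniformly to that of the limit. By Step~2 and~\eqref{eq:tail}, the series in $n$, tested against $\varphi\in C^\infty_c((s,s+1))$, is dominated uniformly in $N$. We may thus pass to the limit in Proposition~\ref{prop:apriori}(iii) with $c=0$, and obtain~\eqref{eq:mild}. By Lemma~\ref{lem:mild}, $(E,\xi)$ is a global tame solution. By uniqueness, two copies of the construction that are conditionally independent given $\zeta$ have the same limit. The solution is therefore a measurable function of $\zeta$.

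\step4 Conclusion.\\
For general $N$, the events $\Omega_N$ and $\Omega_{N'}$, for all dyadic $N'\ge N$, hold together with probability $1-O(N^{-1/100})$. Summing~\eqref{eq:Cauchy} gives the estimate in (ii). Under $\Pb^w_N$, we have $z_0(\tau)=Z^N_{0,\tau}(z_0(0))$, and $z_0(0)$ has density $1+O(\eta)$ on $\T\times[0,1]$, which gives the last claim of (ii). Under $\Pb_N$, the law of $\xi^N_\tau$ does not depend on $\tau$, so the same is true of $\xi_\tau$.\qed

\subsection{Mean-square displacement}
With $t=\tau/\eta$, set
\[D_N(\tau,w):=\frac N{2t}\,\E^w_N\big[(v_0(t)-v_0(0))^2\big]=\frac1{2\tau}\,\E_N^w\big[\dot Y^N_{0,\tau}(z_0(0))^2\big].\]
We always have $|\dot Y^N_{0,\tau}|\lesssim N$ for $\tau\le T_N$. Proposition~\ref{prop:apriori}(ii) then gives, under $\Pb_N$ or $\Pb^w_N$,
\begin{equation}\label{eq:mom}
\E\Big[\sup_{\T\times\R}|\dot Y^N_{0,\tau}|^4\Big]^{1/4}\lesssim L^{3/2}\sqrt\tau,\qquad\eta\le\tau\le T_N.
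\end{equation}

\begin{prop}\label{prop:msd}
The function $D$ is finite and extends continuously to $[0,\infty)\times\R$ with $D(0,\cdot)=D_\beta$. For $\eta\le\tau\le T_N$,
\[|D_N(\tau,w)-D(\tau,w)|\lesssim L^4\big(\sqrt{\eta/\tau}+N^{-\theta/2}\big).\]
\end{prop}

\begin{proof}\mbox{}

\step1 Proof that $\tau|D_N(\tau,w)-D(\tau,w)|\lesssim L^4N^{-\theta}$ for $\eta\le\tau\le T_N$.\\
Use the above couplings for the measures $\Pb^w_N$. For $N\le N'\le2N$, estimates~\eqref{eq:Cauchy} and~\eqref{eq:mom} and H\"older's inequality give
\[\E\Big[\sup_{Q_0}|\dot Y^N_{0,\tau}-\dot Y^{N'}_{0,\tau}|^2\Big]^{1/2}\lesssim N^{-\theta}+L^2N^{-1/400}\lesssim N^{-\theta}.\]
By dyadic summation, the same bound holds with $\dot Y^{N'}$ replaced by the limit $\dot Y$. The point $z_0(0)$ is independent of $\zeta$ and has density $1+O(\eta)$ on $\T\times[0,1]$. The claim follows from~\eqref{eq:D} and~\eqref{eq:mom}. It shows that $D$ is a locally uniform limit of continuous functions on $(0,\infty)\times\R$.

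\step2 Proof that $|D_N(\tau,w)-D_\beta(w)|\lesssim L^2(\tau+\sqrt{\eta/\tau})$ for $\eta\le\tau\le L^{-2}$.\\
Consider the real function $\Psi:=\sum_kW_ke^{ikx_0}\psi_{k,0,\tau}$. By Proposition~\ref{prop:apriori}(iv), in $L^2(\Pb^w_N)$,
\begin{equation}\label{eq:lin}
\dot Y^N_{0,\tau}(z_0(0))=\eta\sum_{j=1}^N\Psi(z_j(0))+O\big(L^2\tau^{3/2}+\sqrt{\eta L}\big).
\end{equation}
Here we used that $\int\Psi m^N=0$, that the term $j=0$ is $O(\eta)$, and that all terms are $O(N)$ outside $\mathcal G_N$. We have
\[\int_\R e^{-ikur}M(w+\eta u)\,du=g_k(r):=\eta^{-1}e^{ikwr/\eta}e^{-k^2r^2/2\beta\eta^2}.\]
Hence $\overline\Psi$ is bounded, and it has mean zero. By Plancherel's identity, $\overline{\Psi^2}\lesssim\tau$.

Given the positions, the sum in~\eqref{eq:lin} has mean $\eta^2\sum_j\overline\Psi(x_j)$, whose second moment is $O(\eta^4N)=O(\eta)$ by~\eqref{eq:dens}. Its conditional variance is $\frac1N\sum_j\overline{\Psi^2}(x_j)+O(\eta)$. By~\eqref{eq:dens} again, the expectation of this variance is, up to $O(\eta)$,
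\[\int_\T\overline{\Psi^2}=\sum_{k\in\K}|W_k|^2\int_{-\tau}^\tau(\tau-|r|)g_k(r)\,dr=\sum_{k\in\K}|W_k|^2\Big(\frac{2\pi\tau M(w)}{|k|}+O(\eta)\Big).\]
The right-hand side is $2\tau D_\beta(w)+O(\eta)$. Squaring~\eqref{eq:lin} proves the claim.

\step3 Conclusion.\\
For small $\tau$, Steps~1 and~2 with $N=\lceil\tau^{-2/\theta}\rceil$ give $|D(\tau,w)-D_\beta(w)|\lesssim\tau|\log\tau|^4$. This proves the continuity at $\tau=0$. The stated estimate follows from this bound and Step~2 if $\tau\le N^{-\theta/2}$, and from Step~1 otherwise.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:proof-main}
Set $g:=f^\circ/M$ and $\tau:=\eta t$. For a function $h$, write $[h]:=h(v_0(t))-h(v_0(0))$, and let $[v]$ be the increment of $v_0$ itself. By~\eqref{eq:mom},
\begin{equation}\label{eq:mom2}
\E_N\big[\,[v]^4\big]^{1/4}\lesssim L^{3/2}\sqrt{t/N}.
\end{equation}

The initial law~\eqref{eq:init} has density $g(v_0)J$ with respect to $\Pb_N$, where
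\[J:=\frac{e^{\beta S}}{\E_N[e^{\beta S}]},\qquad S:=\frac1N\sum_{j=1}^NV(x_0-x_j).\]
The variable $S$ is bounded, and $\E_N[S^2]\lesssim N^{-1}$ by~\eqref{eq:dens}. Hence $\|J-1\|_{L^2(\Pb_N)}\lesssim N^{-1/2}$, and by~\eqref{eq:mom2},
\[\int\phi\,(f_N^t-f^\circ)=\E_N\big[g(v_0(0))[\phi]\big]+O\big(L^{3/2}t^{1/2}N^{-1}\big).\]

The map $(x_j,v_j)_j\mapsto(-x_j,v_j)_j$ preserves $\Pb_N$ and, since $V$ is even, reverses the dynamics. By stationarity, the law of $(v_0(0),v_0(t))$ under $\Pb_N$ is therefore symmetric. This gives
\begin{equation}\label{eq:rev}
\E_N\big[g(v_0(0))[\phi]\big]=-\tfrac12\E_N\big[\,[g][\phi]\big]=-\tfrac12\E_N\big[(g'\phi')(v_0(0))\,[v]^2\big]+O\big(\E_N\big|[v]\big|^3\big).
\end{equation}
The Taylor expansion is uniform because $g$ is bounded and $C^2$, and $\phi$ has compact support.

Since $g'\phi'\in C^1_c$, we may write $(g'\phi')(v)=\eta^{-1}\int(g'\phi')(w)\mathbf 1_{w\le v\le w+\eta}\,dw+O(\eta)$. By~\eqref{eq:mom2} and the definition of $D_N$, we obtain
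\[\frac Nt\int\phi\,(f_N^t-f^\circ)=-\int_\R\phi'g'M\,D_N(\tau,w)\,dw+O\big(L^{3/2}t^{-1/2}+N^{-1/4}\big).\]
As $Mg'=\partial_vf^\circ+\beta vf^\circ$ and $\eta/\tau=1/t$, Proposition~\ref{prop:msd} yields~\eqref{eq:main}. The limits in the sense of distributions follow from the identity
\[N(\partial_tf^t_N)|_{t=N^r\tau}=\partial_\tau\Big(\tau\,\tfrac Nt(f_N^t-f^\circ)\big|_{t=N^r\tau}\Big).\qed\]

\appendix
\section{Separable potentials in higher dimension}\label{app}
Theorem~\ref{th:main} extends to the torus $\T^d$ when the coordinates decouple.

\begin{cor}
Let $V(x)=\sum_{i=1}^dV_i(x^i)$, where each $V_i$ is as in Theorem~\ref{th:main}, and let $D_i$ be the corresponding coefficient~\eqref{eq:D}. Assume that the quotient of $f^\circ$ by the Maxwellian on $\R^d$ is bounded and $C^2$. Then~\eqref{eq:main} holds for $\phi\in C^\infty_c(\R^d)$, with the second integral replaced by
\[\sum_{i=1}^d\int_{\R^d}\partial_i\phi\;D_i\big(tN^{-1/3},v^i\big)\big(\partial_if^\circ+\beta v^if^\circ\big)\,dv.\]
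\end{cor}

\begin{proof}
Under the Gibbs measure, the $d$ coordinates form independent one-dimensional systems. The argument of Section~\ref{sec:proof-main} applies, and~\eqref{eq:rev} now contains the terms
\[\E_N\big[(\partial_ig\,\partial_j\phi)(v_0(0))\,[v^i][v^j]\big].\]
Those with $i=j$ are treated as before. If $i\ne j$, we condition on all systems but the $j$-th and use the symmetry of the law of $(v^j_0(0),v^j_0(t))$ once more. This shows that the term is $O(\E_N|[v]|^3)$.
\end{proof}

\end{document}
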